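\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}{\begin{trivlist}\item[\hspace{\labelsep}{\bf Proof:}]}{\hfill\rule{2mm}{2mm}\end{trivlist}}
\newcommand{\df}{\mathrm{def}}

\begin{document}

\title{\bf Polynomial lower bounds for connectivity sketches without shared randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study networks in which each of the $n$ nodes knows only its neighbors and sends one message to a referee, who must decide whether the network is connected. Messages of $O(\log^3 n)$ bits suffice if the nodes share a random string. We prove that with private coins the messages need $\Omega((n/\log n)^{1/4})$ bits, even if the referee may err with probability $1/3$. If the referee must output a spanning forest, they need $\Omega((n/\log n)^{1/3})$ bits. The previous lower bound for both problems was $\Omega(\log^3 n)$. This settles, in the negative, the question of whether polylogarithmic sketches are possible without shared randomness. The exact exponents remain open.

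The hard networks consist of many components attached to a small hub. We adapt the simulation and pruning argument of Brito and Vaya for radio broadcasting. The hub can say almost nothing about a typical component beyond what that component says about itself. Since the coins are private, the inputs can be pruned so that the hub cannot repeat even that.
\end{abstract}

\section{Introduction}

Whether a network is connected is a global property, but each node sees only its own links. A basic problem in distributed computing is to find how much of this local information must be collected in order to decide connectivity, or to produce a spanning forest. We consider the version with no interaction. Every node writes one message, called its {\it sketch}, and a referee who sees nothing else gives the answer. The cost of a protocol is the length of its longest sketch. Sending the whole neighborhood costs $n$ bits.

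{\bf Shared and private coins.}
Ahn, Guha and McGregor \cite{AGM} showed that $O(\log^3 n)$ bits are enough. Each node sends random linear measurements of its incident edges. When the referee adds the measurements of a set of nodes, the edges inside the set cancel and the edges leaving it remain. This cancellation requires that the nodes use the {\it same} random measurements, although they have had no chance to agree on them.

If each node can only toss its own coins, the best published protocol is that of Holm, King, Thorup, Zamir and Zwick \cite{HKTZZ}. It finds a spanning forest with $O(\sqrt n\log n)$ bits per node. To our knowledge, no lower bound above $\Omega(\log^3 n)$ was known in this setting, so it was open whether shared randomness helps at all. We show that it gives an exponential saving. With private coins, connectivity needs $\Omega((n/\log n)^{1/4})$ bits (Theorem \ref{thm:conn}) and a spanning forest needs $\Omega((n/\log n)^{1/3})$ bits (Theorem \ref{thm:forest}). We do not close the remaining polynomial gap to the upper bound.

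\subsection{Related Work}

The referee model was studied by Becker et al.\ \cite{BMNRST}. With shared randomness its complexity is known for both problems. Nelson and Yu \cite{NY} proved an $\Omega(\log^3 n)$ lower bound for spanning forests, and Yu \cite{Yu} proved the same bound for connectivity.

Robinson and Tan \cite{RT} recently obtained polynomial lower bounds for both problems when the permitted error is tiny, deterministic protocols being the extreme case. Our bounds hold at constant error, and we claim no improvement in their range. On the side of deterministic protocols, Holm and Lolck \cite{HL} reduced the cost of connectivity to $n/3+O(\log n)$ bits.

For two players who send simultaneous messages, the gap between shared and private coins is classical. Equality of $N$-bit strings needs $\Omega(\sqrt N)$ bits with private coins \cite{NS,BK}. Fischer, Oshman and Zwick \cite{FOZ} studied the gap for many players. These arguments do not apply directly to graphs, where every input bit is seen by two players and the other players together send a very long message.

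Our starting point comes from radio networks. Brito and Vaya \cite{BV} proved that deterministic broadcasting takes $\Omega(\sqrt n)$ rounds when the nodes know their neighbors. The next section explains how we use their argument.

\section{Obstacles and outline of the proof}

The networks in \cite{BV} have $\sqrt n$ components that meet only at the source. The proof there has two steps. A simulation shows that the transmissions of the source can be recomputed from descriptions of a few components. A pruning procedure then selects a set of networks on which these descriptions agree, while one component is still free. We follow the same plan, with information about a component in the role of its description.

Suppose that we want to hide a few edges of a node $v$ from the referee. There are two obstacles. If the referee knows the other edges of $v$, then $v$ can send a linear sketch made with its own coins, together with the seed, and the referee subtracts the known edges. So the other edges should be random and mostly unknown. But random edges do not suffice either. The protocol may contain fixed checksums, which all nodes compute alike and in which the random edges cancel. Hence the hard distribution must depend on the protocol, and it must neutralize everything that the nodes can reliably agree on. The proof has three parts.

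The first part is the simulation. If a hub is attached to many independent components, then its short message adds almost nothing to what the messages of a typical component already reveal about that component.

The second part is the pruning. At a small cost in entropy, we can change the input distribution of a component so that the following holds. Any observer with independent coins who learns something about the input must also learn a comparable amount that the component's own messages do not reveal. Together with the first part, this shows that the hub and the other components know almost nothing about a typical component. We may therefore remove that component and send its edges elsewhere. This is the step that fails for shared coins.

The third part places these edges. Many nodes must send their hidden edges into the same small sets, and we arrange this with the threshold theorem of Park and Pham \cite{PP}.

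Several other ingredients have precedents. Attaching many components to one of two sides, with one component deciding the answer, follows \cite{NY,Yu}. The minimization behind the pruning is related to the variational treatment of strong data processing inequalities \cite{AG,AGKN}. Fixing biased coordinates, as in Lemma \ref{lem:prune}(b), is a form of the density restoring argument of \cite{GLMWZ}.

\subsection{Plan of the paper}
Section \ref{sec:model} gives the model and the definitions. Section \ref{sec:main} states four lemmas and derives the two lower bounds from them. The lemmas are proved in Sections \ref{sec:sim}--\ref{sec:place}.

\section{The model and basic definitions}
\label{sec:model}

{\bf Definition} \cite{BMNRST,HKTZZ}: A {\it private-coin protocol of length $s\ge1$} works as follows.

\begin{enumerate}
\item The input is a simple undirected graph on the nodes $[n]=\{1,\dots,n\}$, and $n$ is known to all.
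\item Each node knows its own label and the labels of its neighbors.
\item Each node has its own random coins. The coins of different nodes are independent.
\item Each node sends an $s$-bit string that depends only on its label, its neighbors and its coins. (Messages of varying length can be padded at the cost of one bit.)
\item The referee receives all messages, knows their senders, and may toss coins. Computation is unrestricted.
\item On every input graph, the referee's answer is correct with probability at least $2/3$.
\end{enumerate}

Logarithms are to base $2$. We fix a protocol and the parameters
\[
r=1000s,\qquad h=\lceil 4\kappa\, r\log r\rceil,\qquad q=2^{18}s,\qquad k=3200hs,
\]
where $\kappa$ is the absolute constant of Theorem \ref{thm:pp}.

We write $H$ for entropy, $I$ for mutual information, $D$ for relative entropy and $\|\cdot\|$ for total variation distance. We use the following standard facts (see \cite{CT}).

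\begin{itemize}
\item[(F1)] If $B_1,\dots,B_m$ are independent given $\Theta$, and $M$ is a string of $L$ bits, then $\sum_j I(B_j;M\mid\Theta)\le L$. Indeed, the $j$th term is at most $I(B_j;M\mid\Theta,B_1,\dots,B_{j-1})$, and these terms sum to at most $H(M)$.
\item[(F2)] $\|P-Q\|\le\sqrt{D(P\,\|\,Q)/2}$, by Pinsker's inequality.
\item[(F3)] If $b$ is a uniform bit and $Y$ has distribution $P_b$ given $b$, then $I(b;Y)\le\|P_0-P_1\|$. Indeed, $Y$ can be generated from a copy of $b$ that is erased with probability $1-\|P_0-P_1\|$.
\item[(F4)] If a uniform bit $b$ can be guessed from $Y$ with probability at least $2/3$, then $I(b;Y)>0.08$, by Fano's inequality.
\end{itemize}

\subsection{Channels and pruned distributions}

A {\it channel} on a finite set $R$ is a randomized map from the subsets of $R$ to a finite set. We use the same letter for a channel and for its output. Different channels always use independent internal randomness, which is also independent of their input. The {\it deficiency} of a distribution $\nu$ on the subsets of $R$ is $\df(\nu)=|R|-H(\nu)$.

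\begin{definition}
A distribution $\nu$ is {\em pruned} for a channel $\Theta$ if, for $B\sim\nu$ and every channel $Z$ applied to $B$,
\[
I(B;Z)\le 2\,I(B;Z\mid\Theta).
\]
\end{definition}

\subsection{Blocks, bodies and confusing triples}
\label{sec:bodies}

Let $v$ and $z$ be two nodes, called the {\it gate} and the {\it cap}. A {\it block} for $(v,z)$ is a pair $(R,J)$ of disjoint sets of $r$ further nodes each. On input $B\subseteq R$ the block is wired as follows. Every node of $R\cup J$ is joined to $z$. Each pair in $R\times J$ is an edge with probability $1/2$, independently. The nodes of $B$ are joined to $v$. The nodes of $R\cup J$ have no other edges.

The {\it block channel} maps $B$ to the list of messages sent by $R\cup J$. Its randomness consists of the edges in $R\times J$ and the coins of these nodes. For each $(v,z,R,J)$ we fix one distribution given by Lemma \ref{lem:prune}(a) below for this channel, and call it the {\it block distribution}.

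A {\it body} $\beta$ consists of a gate $v$, a cap $z$ and $q$ disjoint blocks for $(v,z)$. To wire it, join $v$ to $z$ and wire the blocks independently, each on an input drawn from its block distribution. For a set $S$ of nodes outside $\beta$, let $P_\beta(S)$ be the joint distribution of the messages of the gate and the blocks when the gate is also joined to $S$. The message of the cap is not included.

A {\it triple} is an ordered list of three pairwise disjoint sets of nodes, of total size at most $r$. A set {\it contains} a triple if it contains all three of its sets.

\begin{definition}
A triple $(K,S_0,S_1)$ of sets outside $\beta$ is {\em confusing} for $\beta$ if $S_0$ and $S_1$ are nonempty and
\[
\|P_\beta(K\cup S_0)-P_\beta(K\cup S_1)\|\le 1/40 .
\]
\end{definition}

\section{Main theorems}
\label{sec:main}

The first two lemmas are the simulation and the pruning. We write $\Theta_{-j}$ for the list of all $\Theta_i$ with $i\ne j$.

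\begin{lemma}
\label{lem:sim}
Let $B_1,\dots,B_m$ be independent, and suppose that the distribution of each $B_j$ is pruned for a channel $\Theta_j$. Let $M$ be an $L$-bit string computed from $B_1,\dots,B_m$ with fresh randomness. Then
\[
\sum_{j=1}^m I(B_j;\,M,\Theta_{-j})\le 2L .
\]
\end{lemma}

\begin{lemma}
\label{lem:prune}
Let $\Theta$ be a channel on $R$, and let $\iota=I(B;\Theta)$ for a uniformly random $B\subseteq R$.
\begin{enumerate}
\item[(a)] Some distribution of deficiency at most $2\iota$ is pruned for $\Theta$.
\item[(b)] There are disjoint sets $K,R'\subseteq R$ with $|R'|\ge|R|-400\iota$, and a distribution $\nu$ on the subsets of $R'$, with the following properties. It is pruned for the channel $B\mapsto\Theta(K\cup B)$, its deficiency is at most $2\iota$, and $\Pr_{B\sim\nu}[x\in B]\le0.55$ for every $x$.
\end{enumerate}
\end{lemma}

The third lemma applies them to a gate, viewed as the hub of its blocks.

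\begin{lemma}
\label{lem:confuse}
Let $n\ge 2+2(q+1)r$. Choose a body $\beta$ uniformly at random, and then a uniformly random set $R$ of $r$ nodes outside it. With probability at least $7/8$, the set $R$ contains a confusing triple for $\beta$.
\end{lemma}

The fourth lemma distributes the three sets of a triple among three prescribed places. It rests on the following theorem. A $p$-random subset includes each element independently with probability $p$. A family $\mathcal H$ of sets is {\it $p$-small} if there is a family $\mathcal G$ such that $\sum_{G\in\mathcal G}p^{|G|}\le1/2$ and every member of $\mathcal H$ contains a member of $\mathcal G$.

\begin{theorem}[\cite{PP}]
\label{thm:pp}
There is a constant $\kappa\ge1$ with the following property. Let $\mathcal H$ be an upward closed family of subsets of a finite set, whose minimal members have size at most $\ell$, where $\ell\ge2$. If $\mathcal H$ is not $p$-small and $p'=\kappa p\log\ell\le1$, then a $p'$-random subset belongs to $\mathcal H$ with probability at least $1/2$.
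\end{theorem}

\begin{lemma}
\label{lem:place}
Let $|V|\ge100h^2$, and let $\mathcal T$ be a family of triples of subsets of $V$. Suppose that a uniformly random $r$-subset of $V$ contains a member of $\mathcal T$ with probability at least $3/4$. Let $V_1,V_2,V_3$ be uniformly random pairwise disjoint $h$-subsets of $V$. Then, with probability at least $1/4$, some $(T_1,T_2,T_3)\in\mathcal T$ satisfies $T_i\subseteq V_i$ for $i=1,2,3$.
\end{lemma}

\begin{theorem}
\label{thm:conn}
Every private-coin protocol that decides connectivity has length $\Omega((n/\log n)^{1/4})$.
\end{theorem}

\begin{proof}
Put $n_1=2+2h+k(2+2qr+h)$, so that $n_1=O(s^4\log 2s)$. It suffices to derive a contradiction from $n\ge n_1$.

{\it Choosing the labels.} Choose the following disjoint objects uniformly at random in $[n]$: two nodes $a_0,a_1$, two $h$-sets $X_0,X_1$, and, for $i=1,\dots,k$, a body $\beta_i$ and an $h$-set $W_i$. Call $i$ {\it good} if $\beta_i$ has a confusing triple $(K_i,S_{i,0},S_{i,1})$ with
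\[
K_i\subseteq W_i,\qquad S_{i,0}\subseteq X_0,\qquad S_{i,1}\subseteq X_1 .
\]
By Lemma \ref{lem:confuse} and Markov's inequality, at least half of all bodies have the property that a random $r$-set outside the body contains a confusing triple with probability at least $3/4$. Given $\beta_i$, the sets $W_i,X_0,X_1$ are uniformly random disjoint $h$-sets outside it, and at least $kh\ge100h^2$ nodes lie outside it. So Lemma \ref{lem:place} shows that each $i$ is good with probability at least $1/8$. Fix a choice with at least $k/8$ good indices, and fix a triple as above for each of them.

{\it The graph.} Join $a_0$ to all of $X_0$ and $a_1$ to all of $X_1$. For each good $i$, independently, wire $\beta_i$, join its cap to all of $W_i$, draw a uniform bit $b_i$, and join its gate to $K_i\cup S_{i,b_i}$. Join every node not used so far to $a_0$. Finally, for one good index $u$ to be chosen below, join the cap of $\beta_u$ to $a_0$.

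Each set $\beta_i\cup W_i$ is connected through its cap, and it is attached to the star of $a_{b_i}$ because $S_{i,b_i}\neq\emptyset$. Only $\beta_u$ can link the two stars. Hence the graph is connected if and only if $b_u=1$.

{\it The information about $b_u$.} For good $i$, let $Y_i$ be the messages of the gate and the blocks of $\beta_i$, and let $Y$ be the list of all $Y_i$. Let $M$ be the $2hs$ bits sent by $X_0\cup X_1$. The joint distribution of $Y$, $M$ and the bits $b_i$ does not depend on $u$. All other nodes have fixed neighborhoods, so their messages are independent of these variables.

The pairs $(b_i,Y_i)$ are independent. By (F1) we can therefore choose a good $u$ with
\[
I(b_u;M\mid Y)\le\frac{2hs}{k/8}=\frac1{200}.
\]
Given $b_u$, the variable $Y_u$ has distribution $P_{\beta_u}(K_u\cup S_{u,b_u})$. So (F3) gives $I(b_u;Y)=I(b_u;Y_u)\le1/40$. Altogether the messages carry at most $1/40+1/200=0.03$ bits of information about $b_u$. But the referee's answer determines $b_u$ with probability at least $2/3$, which contradicts (F4).
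\end{proof}

For spanning forests it is enough to hide the endpoints of some edges, even if the referee knows which component they enter. This allows a smaller construction.

\begin{theorem}
\label{thm:forest}
Every private-coin protocol that outputs a spanning forest has length $\Omega((n/\log n)^{1/3})$.
\end{theorem}

\begin{proof}
Put $n_2=1+q(1+2h+k)+100h^2$, so that $n_2=O(s^3\log 2s)$. We derive a contradiction from $n\ge n_2$.

{\it Patterns.} For two nodes $w,z$, consider the channel that maps a set $S$ to the message of $w$ when its neighborhood is $\{z\}\cup S$. Its output has $s$ bits. By Lemma \ref{lem:prune}(b), every $r$-set avoiding $w$ and $z$ contains disjoint sets $K,R'$ for which there is a distribution $\nu$ on the subsets of $R'$ such that
\begin{equation}
\label{eq:pattern}
|R'|\ge600s,\qquad \df(\nu)\le2s,\qquad \Pr_{B\sim\nu}[x\in B]\le0.55\ \text{ for all }x,
\end{equation}
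and $\nu$ is pruned for the message of $w$ on the neighborhood $\{z\}\cup K\cup B$. Call such a $(K,R',\nu)$ a {\it pattern} for $(w,z)$.

Say that $w$ {\it fits} $(z,W,X)$ if some pattern has $K\subseteq W$ and $R'\subseteq X$. In that case fix one such pattern $(K_w,R'_w,\nu_w)$, depending only on $(w,z,W,X)$. Apply Lemma \ref{lem:place} to the triples $(K,R',\emptyset)$. For all $w$ and $z$, it shows that $w$ fits with probability at least $1/4$ when $W,X$ are random disjoint $h$-sets avoiding $w$ and $z$.

{\it One component.} A {\it frame} consists of a node $z$, two $h$-sets $W,X$ and a $(k+1)$-set $U$, all disjoint. Let $F$ be the set of nodes of $U$ that fit $(z,W,X)$. Wire the frame by joining $z$ to $W\cup X\cup U$, and joining each $w\in F$ to $K_w\cup B_w$, where the $B_w\sim\nu_w$ are independent. Let $\Theta_w$ be the message of $w\in F$, and let $M$ be the $hs$ bits sent by $X$. Lemma \ref{lem:sim} gives
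\[
\sum_{w\in F}I(B_w;\,M,\Theta_{-w})\le2hs .
\]
Call $w\in F$ {\it hidden} if its term is at most $1/200$. At most $400hs=k/8$ nodes of $F$ are not hidden. Thus, in a uniformly random frame, a uniformly random node of $U$ is hidden with probability at least $1/4-1/8=1/8$.

{\it The graph.} Choose at random a node $u$ and $q$ frames that all have $u\in U$ and are otherwise disjoint. Some choice makes $u$ hidden in at least $q/8$ of the frames. Fix it, and keep only these frames. Wire them independently, except that in each of them $u$ keeps only its edges to $B_u$ and loses its edges to $z$ and $K_u$. All remaining nodes are isolated.

For a kept frame $j$, write $B^j$ for its set $B_u$, and $\Pi^j$ for the messages of its nodes other than $u$. The deleted edges do not affect the nodes of $X$ or of $F\setminus\{u\}$, and the other nodes of the frame apart from $u$ have fixed neighborhoods. Since $u$ is hidden, $I(B^j;\Pi^j)\le1/200$. The pairs $(B^j,\Pi^j)$ are independent. By (F1), there is a $j$ for which the message of $u$, given all the other messages, carries at most $s/(q/8)<1/200$ bits about $B^j$. Put $B=B^j$, and let $A$ consist of all messages and the referee's coins. Then $I(B;A)\le1/100$.

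{\it The contradiction.} Let $\pi=\Pr[B=\emptyset]$. By (\ref{eq:pattern}) we have $|R'|-2s\le H(B)\le1+(1-\pi)|R'|$, so $\pi\le1/200$. The only edges between frame $j$ without $u$ and the rest of the graph join $B$ to $u$. If $B\ne\emptyset$, every spanning forest uses one of them.

Let $\hat x$ be the least node of $X$ in frame $j$ that is adjacent to $u$ in the referee's output, or the least node of that set $X$ if there is none. It is a function of $A$, and
\[
\Pr[\hat x\in B]\ge 2/3-1/200>0.66 .
\]
If $B$ were independent of $A$, this probability would be at most $0.55$ by (\ref{eq:pattern}). By (F2), the true probability is therefore at most $0.55+\sqrt{1/200}<0.63$, a contradiction.
\end{proof}

We have made no attempt to optimize the constants. Theorem \ref{thm:conn} also determines, up to a constant factor, how much shared randomness short sketches require.

\begin{corollary}
A connectivity protocol that uses $d$ shared random bits, in addition to private coins, has length $\Omega(2^{-d}(n/\log n)^{1/4})$. Consequently, $\Theta(\log n)$ shared bits are necessary and sufficient for polylogarithmic length.
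\end{corollary}

\begin{proof}
Each node can send its messages for all $2^d$ values of the shared string, and the referee can pick one value at random. This is a private-coin protocol of length $2^ds$, so the bound follows from Theorem \ref{thm:conn}. For sufficiency, there are fewer than $2^{n^2}$ inputs. Newman's sampling argument \cite{New} therefore reduces the shared randomness of \cite{AGM} to $2\log n+O(1)$ bits.
\end{proof}

\section{Simulation (Proof of Lemma \ref{lem:sim})}
\label{sec:sim}

Put $\Theta=(\Theta_1,\dots,\Theta_m)$ and $Z_j=(M,\Theta_{-j})$. The pairs $(B_j,\Theta_j)$ are independent. Hence $I(B_j;\Theta_{-j}\mid\Theta_j)=0$, and the chain rule gives
\[
I(B_j;Z_j\mid\Theta_j)=I(B_j;M\mid\Theta).
\]
The variables $B_j$ are independent given $\Theta$, so (F1) yields
\begin{equation}
\label{eq:sim}
\sum_{j=1}^m I(B_j;Z_j\mid\Theta_j)\le L .
\end{equation}
Thus what the rest of the network says about a typical $B_j$ can almost be simulated from $\Theta_j$.

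Now view $Z_j$ as a channel applied to $B_j$. Its internal randomness consists of the sets $B_i$ for $i\ne j$, the randomness of their channels, and the randomness used for $M$. All of this is independent of $B_j$ and of the randomness of $\Theta_j$. Since the distribution of $B_j$ is pruned,
\[
I(B_j;Z_j)\le2\,I(B_j;Z_j\mid\Theta_j).
\]
Summing over $j$ and using (\ref{eq:sim}) proves the lemma.

This last step is where private coins are essential. With shared coins, $Z_j$ and $\Theta_j$ could apply the same random hash function to $B_j$. No distribution chosen in advance would prevent that.

\section{Pruning (Proof of Lemma \ref{lem:prune})}
\label{sec:prune}

\subsection{Part (a)}

For a distribution $\nu$ on the subsets of $R$, define
\[
\Phi(\nu)=\df(\nu)+2\,I(B;\Theta),\qquad B\sim\nu .
\]
This is a continuous function on a compact simplex, so it has a minimizer $\nu$. Both terms are nonnegative, and the uniform distribution has value $2\iota$. Hence $\df(\nu)\le2\iota$.

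Let $B\sim\nu$, let $Z$ be any channel applied to $B$, and let $\nu_Z$ be the conditional distribution of $B$ given $Z$. The variables $Z$ and $\Theta$ are independent given $B$. So, conditioned on a value of $Z$, the variable $\Theta$ is still obtained by passing $B$ through the same channel. The same independence gives $I(B;\Theta\mid Z)=I(B;\Theta)-I(Z;\Theta)$. Therefore
\[
\mathbb E\,\Phi(\nu_Z)=|R|-H(B\mid Z)+2\,I(B;\Theta\mid Z)=\Phi(\nu)+I(B;Z)-2\,I(Z;\Theta).
\]
By minimality, $I(Z;\Theta)\le\frac12I(B;Z)$. Using the conditional independence once more,
\[
I(B;Z)=I(B,\Theta;Z)=I(Z;\Theta)+I(B;Z\mid\Theta)\le\tfrac12I(B;Z)+I(B;Z\mid\Theta).
\]
Thus every minimizer of $\Phi$ is pruned for $\Theta$.

\subsection{Part (b)}

Consider all $(K,R',\nu)$ in which $K,R'\subseteq R$ are disjoint and $\nu$ is a distribution on the subsets of $R'$. Define
\[
\Psi(K,R',\nu)=\df(\nu)+2\,I\bigl(B;\Theta(K\cup B)\bigr)+\frac{|R\setminus R'|}{200},\qquad B\sim\nu,
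\]
where $\df(\nu)=|R'|-H(\nu)$. There are finitely many pairs $(K,R')$, so $\Psi$ has a minimizer, which we fix. Taking $K=\emptyset$, $R'=R$ and the uniform distribution shows that the minimum is at most $2\iota$. Hence $\df(\nu)\le2\iota$ and $|R\setminus R'|\le400\iota$. With $K$ and $R'$ fixed, $\nu$ minimizes $\Phi$ for the channel $B\mapsto\Theta(K\cup B)$. It is therefore pruned for this channel, by the proof of part (a).

Let $x\in R'$, and let $\xi$ be the indicator of $x\in B$. Reveal $\xi$, remove $x$ from $R'$, add $x$ to $K$ if $\xi=1$, and replace $\nu$ by the conditional distribution of $B\setminus\{x\}$. In expectation over $\xi$, the three terms of $\Psi$ change as follows.

\begin{enumerate}
\item The deficiency becomes $|R'|-1-H(B\mid\xi)=\df(\nu)-1+H(\xi)$.
\item The mutual information becomes $I(B;\Theta(K\cup B)\mid\xi)$. This is no larger than before, because $\xi$ is a function of $B$.
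\item The last term grows by $1/200$.
\end{enumerate}

Minimality gives $H(\xi)\ge0.995$. A bit that equals $1$ with probability at least $0.55$ has entropy below $0.993$. Hence $\Pr[x\in B]\le0.55$.

\section{Finding a confusing triple (Proof of Lemma \ref{lem:confuse})}
\label{sec:confuse}

Let $v$ and $z$ be the gate and the cap of $\beta$. Choose a uniformly random $r$-set $J$ outside $\beta\cup R$. Then $(R,J)$ is a further block for $(v,z)$, which we number $q+1$. The $q+1$ blocks are exchangeable. Let $\nu$ be the block distribution of $(R,J)$. We show that $\nu$ usually has high entropy and that $P_\beta$ is usually almost constant on it.

{\bf Step 1: the entropy of $\nu$.} Condition on $z$, $R$ and $J^+=J\cup\{v\}$. Then $v$ is uniform in $J^+$. Consider the auxiliary graph in which $z$ is joined to $R\cup J^+$, and each $w\in J^+$ is joined to an independent uniform set $B_w\subseteq R$. Let $\Pi$ be the messages of $R\cup J^+$ in this graph. By (F1),
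\[
\sum_{w\in J^+}I(B_w;\Pi)\le(2r+1)s .
\]
Deleting the message of $w$ from $\Pi$ leaves exactly the output, on input $B_w$, of the channel of the block $(R,J^+\setminus\{w\})$ for $(w,z)$. So the quantity $\iota$ of Lemma \ref{lem:prune}, for the block $(R,J)$, has expectation at most $(2r+1)s/(r+1)\le2s$. With probability at least $15/16$ we have $\iota\le32s$, and then
\begin{equation}
\label{eq:entropy}
H(\nu)\ge r-64s .
\end{equation}

{\bf Step 2: the gate as a hub.} Fix all the labels, and wire the $q+1$ blocks on independent inputs $B_1,\dots,B_{q+1}$ drawn from their block distributions. Let $\Theta_j$ be the messages of block $j$. Let $M$ be the message of $v$ on the neighborhood $\{z\}\cup B_1\cup\dots\cup B_{q+1}$. By Lemma \ref{lem:sim},
\[
\sum_{j=1}^{q+1}I(B_j;\,M,\Theta_{-j})\le2s .
\]
Now average over the labels. By exchangeability, the last term has expectation at most $2s/(q+1)\le2^{-17}$. With probability at least $15/16$ it is at most $2^{-13}$.

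Given $B_{q+1}=S$, the variable $(M,\Theta_1,\dots,\Theta_q)$ has distribution $P_\beta(S)$. Writing $\bar P=\mathbb E_{S\sim\nu}P_\beta(S)$, the bound on the last term reads
\begin{equation}
\label{eq:flat}
\mathbb E_{S\sim\nu}\,D\bigl(P_\beta(S)\,\big\|\,\bar P\bigr)\le2^{-13}.
\end{equation}

{\bf Step 3: the triple.} With probability at least $7/8$, both (\ref{eq:entropy}) and (\ref{eq:flat}) hold. Assume that they do. Let $\mathcal S$ be the family of sets $S\subseteq R$ with $D(P_\beta(S)\,\|\,\bar P)\le2^{-12}$. By Markov's inequality, $\nu(\mathcal S)\ge1/2$. By (F2), every $S\in\mathcal S$ satisfies $\|P_\beta(S)-\bar P\|\le2^{-6.5}<1/80$.

Splitting $\nu$ according to membership in $\mathcal S$ gives
\[
r-64s\le H(\nu)\le1+\tfrac12\log|\mathcal S|+\tfrac12r .
\]
So $\log|\mathcal S|\ge872s-2>\log(r+1)$. A chain of subsets of $R$ has at most $r+1$ members. Hence there are $S,S'\in\mathcal S$, neither of which contains the other. They satisfy $\|P_\beta(S)-P_\beta(S')\|\le1/40$, so $(S\cap S',\,S\setminus S',\,S'\setminus S)$ is a confusing triple contained in $R$.

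\section{Placing a triple (Proof of Lemma \ref{lem:place})}
\label{sec:place}

Put $N=|V|$ and $p=2r/N$. By Chebyshev's inequality, a $p$-random subset of $V$ has at least $r$ elements with probability at least $1-2/r$. In that case we can choose inside it a set distributed as a uniformly random $r$-subset of $V$. So a $p$-random subset contains a member of $\mathcal T$ with probability at least $\frac34(1-2/r)>\frac12$.

For $T=(T_1,T_2,T_3)\in\mathcal T$, let $\hat T=\bigcup_i\,(T_i\times\{i\})$. Let $\mathcal H$ be the family of subsets of $V\times\{1,2,3\}$ that contain some $\hat T$. Its minimal members have size at most $r$.

We claim that $\mathcal H$ is not $p$-small. Suppose that $\mathcal G$ witnesses the contrary. Each $\hat T$ contains some $G\in\mathcal G$. The three sets of $T$ are disjoint, so the projection of this $G$ to $V$ has exactly $|G|$ elements, and it lies in $T_1\cup T_2\cup T_3$. Hence a $p$-random subset of $V$ contains a member of $\mathcal T$ with probability at most $\sum_{G\in\mathcal G}p^{|G|}\le1/2$. This contradicts the first paragraph.

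Put $p'=\kappa p\log r$ and $\mu=p'N=2\kappa r\log r$. Then $2\mu\le h$ and $p'\le1$. Let $V'_1,V'_2,V'_3$ be independent $p'$-random subsets of $V$. By Theorem \ref{thm:pp}, with probability at least $1/2$ some $T\in\mathcal T$ has $T_i\subseteq V'_i$ for all $i$.

Let $E$ be the event that the three random sets are pairwise disjoint and have at most $h$ elements each. A union bound and Chebyshev's inequality give
\[
\Pr[\text{not }E]\le\frac{3\mu^2}{N}+\frac3\mu<\frac14 .
\]
So, conditioned on $E$, a triple as above exists with probability at least $1/4$. On $E$, extend the three sets uniformly at random to pairwise disjoint $h$-sets $V_1,V_2,V_3$. By symmetry, the result is uniformly distributed. Extending the sets preserves the inclusions $T_i\subseteq V_i$, and the lemma follows.

\end{document}
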